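\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\Ent}{\operatorname{Ent}}
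\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}

\begin{document}
\title{Metastability for the planar Potts model at its\\ first-order transition under Glauber dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $q\ge5$, the $q$-state Potts model on the square lattice has a first-order transition at an inverse temperature $\beta_c$. Slightly below $\beta_c$ the disordered phase is stable and the $q$ ordered phases are metastable. We determine their lifetime under Glauber dynamics as $\beta\uparrow\beta_c$, for every $q\geq 5$, on large tori and in infinite volume. Started from the restricted ensemble of an ordered phase, the infinite system melts at time $\exp\{(\Gamma/3+o(1))/(\beta_c-\beta)\}$, where $\Gamma$ is the area of the order--disorder Wulff shape divided by the latent heat. On tori of subexponential size, the mixing time and the inverse spectral gap are $\exp\{(\Gamma+o(1))/(\beta_c-\beta)\}$. We also show that the convex hull of the critical droplet has the Wulff shape. The dynamics is not monotone, and the growth of the stable phase is obtained from a local balance of free energy.
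\end{abstract}

\tableofcontents

\section{Introduction}
A solid heated slightly above its melting point can stay solid for a very long time. Classical nucleation theory explains this by a competition between surface tension and latent heat. Small droplets of liquid shrink, and melting has to wait for a rare fluctuation that creates a droplet of critical size. In a large sample many such droplets appear and grow at once, so the lifetime depends on growth as well as on nucleation.

The planar Potts model with $q\ge5$ colours is the standard lattice model with a temperature-driven first-order transition. At $\beta_c=\log(1+\sqrt q)$, a disordered phase coexists with $q$ ordered phases. In this paper we study its Glauber dynamics for $\beta$ slightly smaller than $\beta_c$. There is then one stable phase, and there are $q$ equivalent metastable ones. Bet, Gallo and Nardi \cite{BGN} studied a landscape with the same degeneracy, produced by a positive external field, on a fixed torus and in the limit $\beta\to\infty$. In their regime the barrier is an energy and the critical droplet has a fixed size. Here the barrier is a free energy, the critical droplet diverges, and the volume may be infinite.

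Our goal is to prove the prediction of nucleation theory with its sharp constant. Let $W$ be the Wulff shape of the order--disorder surface tension and $\cL$ the latent heat, and put $\Gamma=|W|/\cL$. We show that, on a torus of side $L$ or on $\Z^2$, a metastable ordered phase survives until time
\[
\max\Big\{L^{-2}e^{\Gamma/(\beta_c-\beta)},\ e^{\Gamma/(3(\beta_c-\beta))}\Big\}\cdot e^{o(1/(\beta_c-\beta))},
\]
and that it is replaced by the disordered phase at all later times. The first term is the waiting time for a single droplet. The second is the time at which the growing droplets cover space. We also find the mixing time and the spectral gap on tori of subexponential size, and the shape of the critical droplet.

The proof has three parts. First we compute the cost of a disordered droplet at $\beta_c$. Self-duality makes two nested interfaces cost twice as much as one, and two nested interfaces can be compared with a chain of two-point connections. Next we prove a local inequality, valid for every probability distribution: a supercritical droplet that has not spread to its surroundings forces an entropy production of at least $e^{-o(1/(\beta_c-\beta))}$. The right measure of size turns out to be the perimeter of the convex hull. Finally we turn this inequality into growth. A Feynman--Kac bound shows that the first droplets release a large amount of free energy. A local entropy balance shows that the surroundings cannot pay this free energy back, so the metastable phase cannot return. No comparison between trajectories is used, apart from the finite speed of propagation.

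\paragraph{State of art}
Metastability for the Potts model in the limit $\beta\to\infty$ is studied in \cite{NZ,BGNneg,BGN,KS}, and the mean-field model in \cite{CDL,KL}. For the first-order transition on the square lattice, the discontinuity was proved in \cite{DGHMT} and the Gibbs measures were classified in \cite{GM}. Order--disorder interfaces and wetting were analysed in \cite{MMRS} for large $q$ and in \cite{DGO1,DGO2} for all $q>4$. At $\beta_c$ the dynamics on the torus is exponentially slow in $L$ \cite{BCT,GL}, while it is fast for each fixed $\beta<\beta_c$, see \cite{GL,BGPZ}. These results do not give the rate of the slowdown as $\beta\uparrow\beta_c$. Droplet theory for this transition has been discussed in physics \cite{Bi,MM,ICP}, where it is debated whether metastability survives the thermodynamic limit. We know of no earlier published proof of a sharp lifetime at this transition, for any $q$.

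The closest earlier result is the theorem of Schonmann and Shlosman \cite{SS} on the planar Ising model in a vanishing field. It is complemented in finite volume by \cite{GMV}, and its low-temperature counterparts are \cite{DS,CM}. The factor $1/3$ comes from \cite{DS,SS}. The infinite-volume proofs in these papers rest on the monotonicity of the Ising dynamics, which the Potts dynamics lacks.

Several of our tools have known ancestors. Restricted ensembles go back to \cite{PL,CCO}. Moving an interface by updates of thin blocks is the method of \cite{Ma,SS}. The cutting argument in Lemma~\ref{lem:key} is a minimal section argument, see \cite{BIV}. Our treatment of boundary terms in the entropy balance follows Holley and Stroock \cite{HS}, and it has a deterministic analogue in \cite{GS}. The idea that small entropy production forces small Fortuin--Kasteleyn clusters appears, for fixed $\beta<\beta_c$, in \cite{BGPZ}.

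\paragraph{Outline}
Sections~\ref{sec:model} and~\ref{sec:def} contain the model and the definitions, and Section~\ref{sec:main} the main results. Section~\ref{sec:static} is devoted to equilibrium estimates and Section~\ref{sec:local} to the local inequality. The theorems are proved in Section~\ref{sec:dyn}.

\section{Model description}\label{sec:model}
Fix an integer $q\ge5$ and let $\T=(\Z/L\Z)^2$. The Hamiltonian and the Gibbs measure on $\{1,\dots,q\}^{\T}$ are
\[
H(\sigma)=-\sum_{x\sim y}\one_{\{\sigma_x=\sigma_y\}},\qquad \mu_\beta(\sigma)\propto e^{-\beta H(\sigma)},
\]
where the sum is over edges. Throughout, $\beta_c/2\le\beta\le\beta_c$. We write $\mu^1,\dots,\mu^q$ and $\mu^{\dis}$ for the infinite-volume measures at $\beta_c$ with constant and with free boundary conditions.

In the \emph{Glauber dynamics} $(\sigma_t)_{t\ge0}$ each site has a Poisson clock of rate one. When the clock of $x$ rings, $\sigma_x$ is updated by a stochastic matrix that depends only on $\beta$ and on the four neighbouring spins. We assume that this matrix is reversible for the conditional Gibbs law of $\sigma_x$, and that its entries are bounded below by a positive constant. The heat-bath rule and the Metropolis rule of \cite{BGN} are both allowed.

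It is convenient to add the Edwards--Sokal edge variables \cite{ES}. A \emph{configuration} is a pair $\xi=(\sigma,\omega)$, where $\omega$ is a set of \emph{open} edges, each joining two equal spins. Put
\[
\bP(\xi)\propto v^{|\omega|},\qquad v=e^\beta-1 .
\]
The spin marginal of $\bP$ is $\mu_\beta$. The edge marginal is the Fortuin--Kasteleyn (FK) measure, with weights $v^{|\omega|}q^{\#\text{clusters}}$. Given $\omega$, the clusters have independent uniform colours.

The \emph{star} of $x$ consists of the spin at $x$ and the four edges at $x$. After each update of $\sigma_x$ we resample these four edges given the spins. This defines a kernel $\mathsf p_x$, reversible for $\bP$, such that $\mathsf p_x(\xi,\xi')\ge c>0$ whenever $\xi$ and $\xi'$ differ only in the star of $x$. The process $(\xi_t)$ with generator $\sum_x(\mathsf p_x-1)$ has the Glauber dynamics as its spin component. We write $\PP$ for its law and $\nu_t$ for the law of $\xi_t$.

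Between copies driven by the same clocks and random numbers, a disagreement can spread only along successive rings at neighbouring sites. There is a constant $C_*\geq 1$ such that, for $t\ge1$, such a chain travels a distance $C_*t$ from a given site within time $t$ with probability at most $e^{-t}$. We call this the \emph{finite speed of propagation}.

\section{Definitions and notations}\label{sec:def}
\subsection{Model-independent definitions and notations}
\begin{itemize}
\item[-] We write $\Lambda_n=[-n,n]^2$ and $\Lambda_n(x)=x+\Lambda_n$. A subset of $\R^2$ is identified with the sites it contains, and roundings are omitted. Diameters are taken in the sup norm, and $[\gamma]$ is the convex hull of $\gamma$. A \emph{convex body} is a compact convex set with non-empty interior.

\item[-] Let $\tau$ be a norm on $\R^2$, invariant under rotation by $\pi/2$. Its \emph{Wulff shape} and the area of this shape are
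\[
W=\{y:\ x\cdot y\le\tau(x)\text{ for all }x\},\qquad w=|W| .
\]
For a compact convex set $K$, let $P(K)$ be the $\tau$-length of $\partial K$, a segment being counted twice. For a bounded set we put $P(\gamma)=P([\gamma])$. The \emph{free energy} of $K$ is $\cF(K)=P(K)-|K|$.

\item[-] We use the following classical facts \cite{Sch}. The perimeter $P$ is increasing and continuous, and $P(K\cup K')\le P(K)+P(K')$ if $K\cap K'\ne\varnothing$. Moreover,
\begin{equation}\label{steiner}
|K+rW|=|K|+rP(K)+r^2w,\qquad P(K+rW)=P(K)+2rw,\qquad 4w|K|\le P(K)^2,
\end{equation}
with equality in the last relation only for translates of multiples of $W$. Thus $\cF(rW)=w(2r-r^2)$, which has its maximum $w$ at $r=1$. Integrating over inner parallel sets gives $|K|\le rP(K)$, where $r$ is the largest number such that $K$ contains a translate of $rW$. Hence $K$ contains a translate of $W$ whenever $\cF(K)<0$.

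\item[-] $\Ent(\cdot\,|\,\cdot)$ is the relative entropy. The \emph{entropy production} of a law $\nu$ at $x$ is
\[
I_x(\nu)=\frac12\sum_{\xi,\xi'}\Big(\sqrt{\nu(\xi)\mathsf p_x(\xi,\xi')}-\sqrt{\nu(\xi')\mathsf p_x(\xi',\xi)}\Big)^2,
\]
and $I_B=\sum_{x\in B}I_x$. So $I_\T(\nu)$ is the Dirichlet form of $\sqrt{d\nu/d\bP}$. Since $-\frac d{dt}\Ent(\nu_t|\bP)\ge I_\T(\nu_t)$, every initial law satisfies
\begin{equation}\label{global}
\int_0^\infty I_\T(\nu_t)\,dt\le CL^2 .
\end{equation}

\item[-] The \emph{mixing time} $t_{\rm mix}$ is the first time at which the law of $\sigma_t$ is within total variation distance $1/4$ of $\mu_\beta$, for every initial state. The spectral gap of $(\sigma_t)$ is denoted by $\mathrm{gap}$.
\end{itemize}

\subsection{Model-dependent definitions and notations}
\begin{itemize}
\item[-] For a finite set $E$ of edges of $\Z^2$, let $\phi^1_E$ and $\phi^0_E$ be the FK measures at $\beta$ with all other edges open and closed, respectively. They are called \emph{wired} and \emph{free}. For a set $V$ of sites, $\phi^i_V$ refers to the edges touching $V$. At $\beta_c$ we write $\psi^i_E$ and $\psi^i_V$, and $\psi^1,\psi^0$ are the infinite-volume limits. Their edge densities are $\rho_1$ and $\rho_0$.

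\item[-] Two adjacent faces are joined by a \emph{dual edge} if the edge between them is closed. Dual paths, circuits and clusters are made of dual edges. The dual cluster of the face $y$ is $\gamma_y$.

\item[-] From now on $\tau$ is half the inverse correlation length of the disordered phase,
\[
\tau(x)=-\lim_{n\to\infty}\frac1{2n}\log\psi^0(0\lra nx)=-\lim_{n\to\infty}\frac1{2n}\log\big(\mu^{\dis}(\sigma_0=\sigma_{nx})-1/q\big).
\]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} show that $\tau$ acts as the order--disorder surface tension.

\item[-] The \emph{latent heat} is $\cL=2\mu^1(\sigma_0=\sigma_{e_1})-2\mu^{\dis}(\sigma_0=\sigma_{e_1})$. Put $\Delta=2(\rho_1-\rho_0)=(1-e^{-\beta_c})\cL$ and $s=\log(\sqrt q/v)$. The \emph{critical length} is
\[
N=\frac1{\Delta s}\sim\frac1{\cL(\beta_c-\beta)}\qquad(\beta\uparrow\beta_c).
\]

\item[-] A connected set $\gamma$ of dual edges is \emph{supercritical} if $P(\gamma)>2wN$, that is, if its perimeter exceeds that of $NW$. On the torus this refers to the periodic lift to $\Z^2$. Let $A_x$ be the event that $\Lambda_{C_0N}(x)$ contains a supercritical set, and let $\cA$ be the set of sites $x$ for which $A_x$ holds. We fix $C_0$ so large that all other connected sets of dual edges have diameter less than $C_0N/2$. Growing a connected subset edge by edge shows that every site within distance one of a supercritical set belongs to $\cA$.

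\item[-] Let $\cR=\{\cA=\varnothing\}$ be the event that no dual cluster is supercritical. On $\cR$ the lift has a unique infinite open cluster, called the \emph{sea}, and every other cluster is surrounded by a dual circuit. The \emph{restricted ensemble} of colour $m$ is
\[
\pi^m=\bP(\,\cdot\mid\cR,\ \text{the sea has colour }m).
\]
\end{itemize}

\section{Main results}\label{sec:main}
All limits are taken as $\beta\uparrow\beta_c$, that is, as $N\to\infty$.
\begin{assumption}\label{ass}
The side $L=L(\beta)$ satisfies $L/N\to\infty$ and $N^{-1}\log L\to\kappa\in[0,\infty]$.
\end{assumption}
This assumption is in force in the rest of the paper, and $m\in\{1,\dots,q\}$ is arbitrary.

\subsection{Stable and metastable phases}
\begin{proposition}[Identification of the phases]\label{prop:phases}
The spin marginal of $\pi^m$ converges locally to $\mu^m$, whereas $\mu_\beta$ converges locally to $\mu^{\dis}$.
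\end{proposition}

\subsection{Asymptotic behavior of the lifetime and of the mixing time}
\begin{theorem}[Lifetime of the metastable phases]\label{thm:life}
Let $\lambda_c=\max\{w-2\kappa,\ w/3\}$. Start the dynamics from $\pi^m$, and let $t=t(\beta)$ satisfy $N^{-1}\log t\to\lambda\in[0,\infty]$.
\begin{itemize}
\item[\rm(a)] If $\lambda<\lambda_c$, the law of $\sigma_t$ converges locally to $\mu^m$.
\item[\rm(b)] If $\lambda>\lambda_c$, the law of $\sigma_t$ converges locally to $\mu^{\dis}$.
\end{itemize}
The same holds with $\lambda_c=w/3$ for the dynamics on $\Z^2$, started from any weak limit point of $\pi^m$ as $L\to\infty$.
\end{theorem}

Since $wN\sim\Gamma/(\beta_c-\beta)$ with $\Gamma=w/\cL$, this is the formula of the introduction. The next result concerns the worst initial state.

\begin{theorem}[Mixing time and spectral gap]\label{thm:mix}
If $\kappa=0$, then
\[
\lim_{\beta\uparrow\beta_c}(\beta_c-\beta)\log t_{\rm mix}=\lim_{\beta\uparrow\beta_c}(\beta_c-\beta)\log\frac1{\mathrm{gap}}=\frac{|W|}{\cL}.
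\]
\end{theorem}

\subsection{The gate for the metastable transition}
\begin{theorem}[Nucleation time and critical droplet]\label{thm:gate}
Let $\kappa<w/2$. Start from $\pi^m$ and let $T_\cR$ be the exit time from $\cR$. Then $N^{-1}\log T_\cR\to w-2\kappa$ in probability. For every $\epsilon>0$, with probability tending to one, the convex hull of each supercritical dual cluster at time $T_\cR$ is within Hausdorff distance $\epsilon N$ of a translate of $NW$.
\end{theorem}

\begin{remark}
Theorems~\ref{thm:life} and~\ref{thm:gate} start from the restricted ensemble. We do not treat a start from a monochromatic configuration or from $\mu^m$ itself, which would also require control of the initial relaxation inside the metastable phase. Nor do we treat supercooling, $\beta\downarrow\beta_c$, where droplets of different colours obstruct one another.
\end{remark}

\section{Free energy landscape analysis}\label{sec:static}
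\subsection{Known properties}
We use the following standard properties of FK measures, see \cite{Gr}. They are positively associated and have finite energy. They increase with $\beta$ and with the boundary condition. The dual of $\psi^0_E$ is a wired measure at $\beta_c$. The measures $\psi^0$ and $\psi^1$ are ergodic, and they are the edge marginals associated with $\mu^{\dis}$ and $\mu^m$. We also need two deep results.
\begin{itemize}
\item[(K1)] \cite{DGHMT} For $q>4$, $\psi^1$ has an infinite cluster, while $\psi^0(0\lra\partial\Lambda_n)\le e^{-cn}$.
\item[(K2)] \cite[Theorem 1.2]{GM} Every Gibbs measure of the Potts model on $\Z^2$ at $\beta_c$ is a convex combination of $\mu^{\dis},\mu^1,\dots,\mu^q$.
\end{itemize}
By (K1), $\Delta>0$ and $\tau$ is a norm. By positive association, $\psi^0(0\lra x)\le e^{-2\tau(x)}$.

If we reveal the infinite cluster under a wired measure, or some clusters under a free measure, then the remaining edges have a free law. This law is dominated by $\psi^0$. Dually, if we reveal some dual clusters under $\psi^1_E$, the remaining edges have a wired law, which dominates $\psi^1$. Revealing clusters one at a time gives, for increasing functions $g_i\ge0$,
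\begin{equation}\label{distinct}
\psi^1_E\Big(\prod_ig_i(\gamma_{y_i});\ \gamma_{y_1},\dots,\gamma_{y_k}\text{ are distinct}\Big)\le\prod_i\psi^1\big(g_i(\gamma_{y_i})\big).
\end{equation}

\subsection{The cost of a droplet at the transition point}
\begin{lemma}\label{lem:lower}
For every compact convex $K$ and every $a>0$,
\[
\psi^1_{n(K+aW)}(\text{a dual circuit surrounds }nK)\ge e^{-nP(K)-o(n)} .
\]
\end{lemma}
\begin{proof}
Call this probability $x_n$. Let $6b\le a$, $K_j=K+jbW$ and $\psi=\psi^1_{nK_5}$. Let $O$ be the event that an open circuit in $nK_2$ surrounds $nK_1$, and $D$ the event that a dual circuit surrounds $nK_2$. By (K1) and duality, $\psi(O)\to1$.

Take a convex polygon strictly between $K_2$ and $K_4$, and faces $y_i$ spaced at distance about $M$ along its dilation by $n$. Given $\epsilon>0$, fix $M$ and then $M'$ large. By the definition of $\tau$ and duality, under the wired measure in $\Lambda_{M'}(y_i)$ a dual path joins $y_i$ to $y_{i+1}$ with probability at least $e^{-2(1+\epsilon)\tau(y_{i+1}-y_i)}$. These connections together imply $D$. Positive association and comparison of boundary conditions give
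\[
\psi(D\mid O)\ge e^{-2(1+2\epsilon)nP(K_4)} .
\]
On the other hand, on $D$ the infinite cluster avoids $nK_2$. Revealing it gives $\psi(O\mid D)\le\psi^0_{nK_5}(O)$, which is at most $x_n$ by self-duality. Also $\psi(D)\le x_n$. Hence $x_n^2\ge\psi(O\cap D)$, and we let $\epsilon$ and $b$ tend to zero.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\psi^1(P(\gamma_y)\ge n)\le e^{-n+o(n)}$.
\end{lemma}
\begin{proof}
By duality we may consider the open cluster $\cC$ of the origin under $\psi^0$. By (K1) we may assume that $\cC\subset\Lambda_{An}$ for a large constant $A$. Fix $\epsilon>0$. By compactness, it suffices to show that every compact convex $K$ with $P(K)\ge1$ has a Hausdorff neighbourhood that contains $[\cC]/n$ with probability at most $e^{-n(P(K)-3\epsilon)}$.

Choose extreme points $x_1,\dots,x_k$ of $K$ whose hull has perimeter at least $P(K)-\epsilon$. Let $b$ be small and $K_j=K+jbW$. If $[\cC]/n$ is close enough to $K$, then $\cC\subset nK_1$ and, the $x_i$ being extreme, $\cC$ comes within distance $bn$ of each $nx_i$. Call this event $F$. Let $F'\supset F$ be the increasing event that some open connected subset of $nK_1$ comes within distance $bn$ of each $nx_i$.

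Given $\cC$ on $F$, with probability at least $1/2$ no open path joins $nK_1$ to $(nK_2)^c$. Revealing the clusters of $(nK_2)^c$ then gives $\psi^0(F)\le2\psi^0_{nK_2}(F')$. Now let $\psi=\psi^1_{nK_4}$, and let $D$ be the event that a dual circuit surrounds $nK_3$. Revealing the infinite cluster and using Lemma~\ref{lem:lower}, we get
\begin{equation}\label{double}
\psi(D\cap F')\ge\psi(D)\,\psi^0_{nK_2}(F')\ge\tfrac12e^{-nP(K_3)-o(n)}\psi^0(F).
\end{equation}

On $D\cap F'$, start from a site of the open set near each $nx_i$, and open a horizontal or vertical segment of length at most $Cbn$ that leaves $nK_5$. The $k$ segments cut the annulus $nK_5\setminus nK_1$ into $k$ sectors, and the dual circuit contains an arc crossing each sector. After the modification these arcs lie in distinct dual clusters. Indeed, the two segments bounding a sector, together with the open set, separate that sector from the others. Each arc joins points within distance $Cbn$ of two of the $nx_i$, and these pairs form a closed tour of all the $x_i$. Such a tour has $\tau$-length at least $P(K)-\epsilon$. Finite energy and \eqref{distinct} give
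\[
\psi(D\cap F')\le\exp\{-2n(P(K)-\epsilon)+Ckbn+o(n)\}.
\]
Comparing with \eqref{double} and taking $b$ small completes the proof.
\end{proof}

\subsection{The bulk gain below the transition point}
Let $X$ be the number of closed edges in $E$, and let $\bar X=X-(1-\rho_1)|E|$. Then
\[
\phi^1_E(F)=\frac{Z_E(F)}{Z_E},\qquad\text{where}\quad Z_E(F)=\psi^1_E\big(\one_Fe^{s\bar X}\big),\quad Z_E=\psi^1_E\big(e^{s\bar X}\big).
\]
In this section all sets $E$ have diameter $O(N)$, so that $s\bar X=O(N)$.

Fix a small $\theta>0$ and then a large $\ell$. A site $x$ is \emph{ordered} if no dual path crosses $\Lambda_\ell(x)\setminus\Lambda_{\ell/2}(x)$ and the fraction of open edges in $\Lambda_\ell(x)$ is within $\theta$ of $\rho_1$. It is \emph{disordered} if no open path crosses this annulus and the fraction is within $\theta$ of $\rho_0$. Otherwise it is \emph{bad}. Below, constants $C$ do not depend on $\theta$ or $\ell$.

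\begin{lemma}\label{lem:cg}
Let $\Omega$ be a convex body and let $\ell\ge\ell_0(\theta)$. Under $\psi^1_{N\Omega}$, the fraction of bad sites in $N\Omega$ exceeds $\theta$ with probability at most $e^{-cN^2}$.
\end{lemma}
\begin{proof}
For large $\ell$, the origin is bad with probability at most $\theta/4$ under both $\psi^0$ and $\psi^1$. By (K2) and compactness there is $M$ such that, at $\beta_c$, this probability is at most $\theta/3$ given any spins outside $\Lambda_M$. View $\psi^1_{N\Omega}$ as the edge marginal of the joint measure with constant boundary spins. Split the sites far from the boundary into sublattices of spacing $2M+2$. On each sublattice the events of being bad are independent given the spins outside the corresponding boxes, and Hoeffding's inequality applies.
\end{proof}

Call $E$ \emph{regular} if at most $C\theta N^2$ sites are within distance $2\ell$ of both $E$ and its complement. Convex domains are regular for large $N$. Let $Y$ be the number of disordered sites $x$ such that all edges of $\Lambda_\ell(x)$ are in $E$. If $E$ is regular and contains at most $C\theta N^2$ bad sites, then averaging the local edge densities gives
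\begin{equation}\label{bulk}
|s\bar X-Y/N|\le C\theta N .
\end{equation}
Call a dual cluster \emph{large} if its diameter is at least $\ell$. Every disordered site is surrounded by a large dual cluster, so
\begin{equation}\label{hulls}
Y\le\Big|\bigcup_{\gamma\text{ large}}[\gamma]\Big| .
\end{equation}

\begin{lemma}\label{lem:moment}
Let $A<\infty$, $\lambda<1$ and $a(\gamma)=\min\{AP(\gamma)^2/N,\ \lambda P(\gamma)\}$. If $\ell\ge\ell_0(\theta,A,\lambda)$, then for all $E\subset\Lambda_{AN}$,
\[
\psi^1_E\Big(\exp\sum_{\gamma\text{ large}}a(\gamma)\Big)\le e^{\theta N}.
\]
\end{lemma}
\begin{proof}
Put $g(\gamma)=(e^{a(\gamma)}-1)\one_{\{\gamma\text{ large}\}}$. Expanding $\prod_\gamma(1+g(\gamma))$ and using \eqref{distinct} bounds the left side by $\exp\{CA^2N^2\psi^1(g(\gamma_y))\}$. Moreover,
\[
N\psi^1(g(\gamma_y))\le A\,\psi^1\big(P(\gamma_y)^2e^{\lambda P(\gamma_y)};\ \gamma_y\text{ large}\big),
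\]
which tends to zero as $\ell\to\infty$ by Lemma~\ref{lem:upper}.
\end{proof}

Since $E$ is arbitrary, the lemma also applies to the clusters that remain after some dual clusters have been revealed. For convex bodies $K\subset\Omega$, put
\[
\cF_*(K,\Omega)=\min\{\cF(K'):\ K'\text{ compact convex},\ K\subset K'\subset\Omega\}.
\]

\begin{lemma}\label{lem:weights}
Let $K\subset\Omega$ be convex bodies.
\begin{itemize}
\item[\rm(a)] If $K$ lies in the interior of $\Omega$, then $Z_{N\Omega}(NK\nlra\infty)\ge e^{-N\cF(K)-o(N)}$.
\item[\rm(b)] If $\Omega\subset K+\frac12W$, then $Z_{N\Omega}(NK\nlra\infty)\le e^{-N\cF_*(K,\Omega)+o(N)}$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cg} we may use \eqref{bulk}, up to an error $e^{CN-cN^2}$. In both parts we let $\theta\to0$ at the end.

(a) The event has $\psi^1_{N\Omega}$-probability at least $e^{-NP(K)-o(N)}$, by Lemma~\ref{lem:lower}. Given the infinite cluster, the law in $NK$ is dominated by $\psi^0$. An ordered site is surrounded by an open circuit of diameter at least $\ell$. So with conditional probability at least $1/2$, at most $C\theta N^2$ sites of $NK$ are ordered. Then $Y\ge(|K|-C\theta)N^2$, unless there are too many bad sites.

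(b) On the event, the hull of some dual cluster $\gamma_*$ contains $NK$, up to an error $o(N)$ in distance. Hence $|[\gamma_*]|/N\le P(\gamma_*)-N\cF_*(K,\Omega)+o(N)$. The set $N(\Omega\setminus K)$ is covered by the curves $\partial(NK+rW)$ with $r\le N/2$, and each has $\tau$-length at most $P(\gamma)$ inside $[\gamma]$. So every other cluster $\gamma$ adds at most $\min\{P(\gamma)^2/(4wN),P(\gamma)/2\}$ to $Y/N$. Sum over a face of $\gamma_*$ and over the integer part of $P(\gamma_*)$. Apply Lemma~\ref{lem:upper} to $\gamma_*$ and Lemma~\ref{lem:moment} to the other clusters.
\end{proof}

The next lemma says that a wired boundary cannot sustain order in a large Wulff shape.

\begin{lemma}\label{lem:key}
For every $b>0$ there is $c>0$ such that, for large $N$ and all $z\in\R^2$,
\[
\phi^1_{z+4NW}\big(z+(4-b)NW\lra\infty\big)\le e^{-cN}.
\]
\end{lemma}
\begin{proof}
We may take $z\in[0,1]^2$. This bounded shift affects none of the estimates, so we omit it. Lemma~\ref{lem:weights}(a) gives $Z_{4NW}\ge e^{8wN-o(N)}$. Every dual cluster has $P(\gamma)\le8wN+C$, so $|[\gamma]|\le(2N+C)P(\gamma)$ by \eqref{steiner}. By \eqref{hulls} and Lemma~\ref{lem:moment}, $\psi^1_{4NW}(e^{\lambda Y/N})\le e^{\theta N}$ for any fixed $\lambda<1/2$ and large $\ell$. Given $\epsilon>0$, \eqref{bulk} therefore yields
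\[
Z_{4NW}\big(Y\le(16w-\epsilon)N^2\big)\le e^{(1-\lambda)(16w-\epsilon)N+C\theta N}\le e^{(8w-\epsilon/4)N},
\]
if $\lambda$ is close to $1/2$ and $\theta$ is small. Disordered sites are not in the infinite cluster. So, except with probability $e^{-cN}$, the infinite cluster has at most $2\epsilon N^2$ sites in $4NW$.

Suppose that this holds and that the infinite cluster meets $(4-b)NW$. There are $c_0bN$ disjoint sets of at most $CN$ sites, each separating $(4-b/2)NW$ from $(4NW)^c$. One of them has at most $C\epsilon N/b$ sites in the infinite cluster. Close all edges at these sites. This modification, including the choice of the sites, costs a factor $e^{\epsilon'N}$, where $\epsilon'\to0$ as $\epsilon\to0$. The new configuration has an open path of diameter at least $c_0bN$ that is not connected to infinity. By (K1) this has probability at most $CN^2e^{-c_1bN}$, with $c_1$ independent of $\epsilon$. It remains to take $\epsilon$ small.
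\end{proof}

\subsection{The restricted ensemble}
\begin{lemma}\label{lem:restricted}
Fix finitely many faces. Let $\gamma_1,\dots,\gamma_k$ be the distinct dual clusters containing them, $P_{\rm tot}=\sum_iP(\gamma_i)$, and $K$ the hull of their union. For $u,a\ge0$,
\begin{equation}\label{tails}
\pi^m(P_{\rm tot}\ge uN)\le e^{-uN/2+o(N)},\qquad\pi^m(P_{\rm tot}\ge uN,\ |K|\le aN^2)\le e^{-(u-a)N+o(N)}.
\end{equation}
Moreover,
\begin{equation}\label{tight}
\lim_{\ell\to\infty}\limsup_{N\to\infty}\pi^m(\text{a dual circuit of diameter at least $\ell$ surrounds }0)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Lambda=\Lambda_{3C_0N}$ and $\Lambda'=\Lambda_{4C_0N}$. Reveal the dual clusters of all faces outside $\Lambda$. On $\cR$ they avoid $\Lambda_{2C_0N}$. The component of unrevealed faces at the origin fills the inside of an open circuit. Let $E$ be the set of edges separating two of its faces. Given $E$ and the other edges, the law on $E$ is $\phi^1_E(\cdot\mid\cR)$.

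Let $\mathcal H$ be the event that at most $\theta|\Lambda'|$ sites of $\Lambda$ are bad. Opening the boundary circuit of $\Lambda'$ preserves $\cR$ and $\mathcal H^c$, and costs a factor $e^{CN}$. The law inside this circuit is then a wired measure conditioned on $\cR$, whose density with respect to the wired measure at $\beta_c$ is at most $e^{CN}$. So $\pi^m(\mathcal H^c)\le e^{-cN^2}$ by Lemma~\ref{lem:cg}.

The circuit around $E$ is open and runs along the revealed dual clusters. Hence every site within distance $\ell/4$ of it is bad or within distance $2\ell$ of $\partial\Lambda$. So $E$ is regular on $\mathcal H$. For regular $E$ and large $\ell$, comparison with wired boxes gives $\psi^1_E(\bar X)\ge-C\theta N^2$. Also $\psi^1_E(\cR)\to1$ by (K1). Jensen's inequality now gives $Z_E(\cR)\ge e^{-C\theta N}$. By \eqref{bulk}, every event $F$ concerning the dual clusters in $E$ satisfies
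\begin{equation}\label{reduce}
\pi^m(F)\le e^{-cN^2}+e^{C\theta N}\max_E\psi^1_E\big(\one_{F\cap\cR}\,e^{Y/N}\big).
\end{equation}

On $\cR$ we have $|[\gamma]|/N\le\min\{P(\gamma)^2/(4wN),P(\gamma)/2\}$ for every $\gamma$. Reveal $\gamma_1,\dots,\gamma_k$. In the bound \eqref{hulls} they contribute at most $\min\{P_{\rm tot}/2,|K|/N\}$ to $Y/N$. The other clusters contribute a factor $e^{\theta N}$, by Lemma~\ref{lem:moment}. By \eqref{distinct} and Lemma~\ref{lem:upper}, $P_{\rm tot}$ has bounded exponential moments of every order less than one. This proves \eqref{tails}.

Let $U$ be the sum of $|[\gamma]|$ over the large clusters in $E$. Lemma~\ref{lem:moment} with $\lambda=3/4$ gives $\psi^1_E(\one_\cR e^{3U/(2N)})\le e^{\theta N}$. Since $Y\le U$, \eqref{reduce} shows that $\pi^m(U\ge C'\theta N^2)\to0$ for a suitable $C'$. Every dual circuit surrounding a site of $\Lambda_{C_0N}$ lies in $E$, so translation invariance gives \eqref{tight}.
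\end{proof}

\begin{cor}\label{cor:exit}
Update a given site once, starting from $\pi^m$. The probability of leaving $\cR$ is at most $e^{-wN+o(N)}$. For every $\epsilon>0$ there is $c>0$ such that, with probability at least $1-e^{-(w+c)N}$, the hull of any supercritical cluster created is within distance $\epsilon N$ of a translate of $NW$.
\end{cor}
\begin{proof}
At the cost of a bounded factor we may assume that the four edges at the site are initially open. A new supercritical cluster is obtained by joining the clusters of some of the four adjacent faces. With the notation of Lemma~\ref{lem:restricted} for these faces, its hull is $K$ and $P_{\rm tot}\ge P(K)-C\ge2wN-C$. The first claim follows from \eqref{tails}.

By compactness and the equality case in \eqref{steiner}, there is $\epsilon'>0$ such that a hull that is not $\epsilon N$-close to a translate of $NW$ satisfies $P(K)\ge(2w+\epsilon')N$ or $|K|\le(w-\epsilon')N^2$. The two bounds in \eqref{tails} cover these two cases.
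\end{proof}

\section{Entropy production of a droplet}\label{sec:local}
In this section $\nu$ is an arbitrary law on the configurations of the torus, or of a box with free boundary conditions that contains all the sites involved. All estimates are uniform in $\nu$. For a large integer $R$, define
\[
G_x=\{x+RNW\nlra(x+2RNW)^c\}.
\]
On $G_x$ a dual circuit, far larger than the critical droplet, surrounds $x$. Our aim is the following inequality.

\begin{proposition}[Local inequality]\label{prop:local}
Let $\eta>0$. For every sufficiently large $R$, and then for all large $N$,
\[
\nu(A_x\setminus G_x)+e^{-wN}\nu(G_x^c)\le e^{\eta N}I_{x+3RNW}(\nu)+e^{-10wN}.
\]
\end{proposition}

\subsection{Updates of thin blocks}
A set $B$ of sites has \emph{width} at most $n$ if it can be ordered so that at most $n$ edges join any initial segment to the rest of $B$. A subset of a strip of thickness $b\ge1$ has width at most $Cb$. For a fixed convex body $K$ and large $N$, the annulus $N(K+\delta W)\setminus NK$ has width at most $C\delta N$, as one sees by sweeping it with the normal rays of $K$. Here $C$ depends only on $q$.

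A \emph{$B$-class} is the set of all configurations that agree with a given one, except on a specified collection of spins and edges from the stars of $B$. Its \emph{Gibbs law} is $\bP$ conditioned on the class.

\begin{lemma}\label{lem:block}
Let $B$ have width at most $n$, and put $T_B=|B|e^{C(n+1)}$ and $f=\sqrt{d\nu/d\bP}$.
\begin{itemize}
\item[\rm(a)] Let $\bar f$ be the conditional expectation of $f$ given everything outside the stars of $B$. Then $\|f-\bar f\|_2^2\le T_BI_B(\nu)$.
\item[\rm(b)] Let $F$ be a disjoint union of $B$-classes. Suppose that in each class the event $A$ has Gibbs probability at most $\alpha\le1$, and the event $A'$ has Gibbs probability at least $p$. Then
\[
\nu(F\cap A)\le6p^{-1}\big(T_BI_B(\nu)+\alpha\,\nu(F\cap A')\big).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is the usual canonical path bound \cite{Ma,BKMP}. To go from $\xi$ to $\xi'$, update the stars in the given order. After $i$ steps the configuration equals $\xi'$ on the first $i$ sites and $\xi$ on the others, with the edges between the two groups closed. The pair $(\xi,\xi')$ is determined by this hybrid, the complementary hybrid and the states of the cut edges. The product of the weights of the two hybrids differs from $\bP(\xi)\bP(\xi')$ by at most a factor $C^{n+1}$. The Cauchy--Schwarz inequality along the paths gives (a).

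For (b), let $\tilde f$ be the average of $f$ on each class. Then $\epsilon:=\|(f-\tilde f)\one_F\|_2^2\le\|f-\bar f\|_2^2$. We have $\nu(F\cap A)\le2\epsilon+2\alpha\|\tilde f\one_F\|_2^2$ and $p\|\tilde f\one_F\|_2^2\le2\epsilon+2\nu(F\cap A')$.
\end{proof}

The only monotonicity that we need is the following one-sided comparison at equilibrium.

\begin{lemma}\label{lem:dom}
Let $U\subset V$, where $V$ is a bounded convex set. Consider a class in which the spins of $U$ and a set $E$ of edges touching $U$ may vary. Suppose that all other edges touching $U$ are closed, and that each endpoint of an edge of $E$ is in $U$ or outside $V$. Then the Gibbs law of the edges of $E$ is dominated by $\phi^1_V$ conditioned to have all its edges outside $E$ closed.
\end{lemma}
\begin{proof}
Sum over the spins in $U$. The result is the stated FK measure, further conditioned on the decreasing event that no two frozen sites of different colours are joined through $E$. Now use positive association.
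\end{proof}

Call $x$ \emph{$b$-deep} in $V$ if $x\in z+(4-b)NW$ and $z+4NW\subset V$ for some $z$. In the setting of Lemma~\ref{lem:dom}, Lemma~\ref{lem:key} gives
\begin{equation}\label{deep}
\text{a $b$-deep site is joined to $V^c$ through $E$ with Gibbs probability at most $e^{-c(b)N}$.}
\end{equation}
For $r\ge4$, all sites of $(r-b)NW$ are $b$-deep in $rNW$. A site at distance at least $CbN$ from the boundary of a half-plane is $b$-deep in a large bounded convex subset of it.

\begin{proof}[Proof of Proposition~\ref{prop:phases}]
Condition $\bP$ on arbitrary spins outside $4NW$. By \eqref{deep}, the clusters of the outside avoid $3NW$ with probability at least $1-e^{-cN}$. Given these clusters, the remaining edges have a free law. For each fixed $k$, this law lies between $\phi^0_{\Lambda_k}$ and $\psi^0$. Hence
\begin{equation}\label{uniform}
\mu_\beta(\,\cdot\mid\text{spins outside }4NW)\to\mu^{\dis}\quad\text{locally, uniformly in the condition.}
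\end{equation}

Next consider $\pi^m$. By \eqref{tails}, with probability tending to one, no change inside a fixed box can violate the conditioning. So every local limit of $\pi^m$ is a Gibbs measure at $\beta_c$ with its edge variables, and (K2) applies. In each phase other than $\mu^m$, the origin is surrounded by arbitrarily large circuits that are either dual, or open with a colour different from $m$. Under $\pi^m$, a circuit of the second kind is not in the sea, so it is surrounded by a dual circuit. By \eqref{tight}, the other phases have weight zero.
\end{proof}

\subsection{Sweeping with a half-plane}
Let $h$ be an affine function with unit gradient, and let $b>0$. Given a set $U_0$ of sites, let $J_j$ be the event that no open path in $U_0$ joins $\{h>jbN\}$ to $\{h\le(j-1)bN\}$. Put $J=\bigcap_{j\ge2}J_j$.

\begin{lemma}\label{lem:sweep}
Let $F$ be an event and $U_0$ a random subset of a fixed set $\Lambda$ of diameter $O(N)$. Put $U_1=U_0\cap\{h>bN\}$. Suppose that, on $F$, all edges from $U_1$ to $U_0^c$ are closed. Suppose also that $F$ and $U_0$ are unaffected by changes of the spins in $U_1$ and of the edges inside $U_0$ that touch $U_1$. Then, for large $N$,
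\[
\nu(F\setminus J)\le e^{CbN}I_\Lambda(\nu)+e^{-c(b)N}\nu(F).
\]
\end{lemma}
\begin{proof}
Fix $j\ge2$. On $F\cap J_{j+1}$, freeze the clusters in $U_0$ of the sites with $h>(j+1)bN$. They lie in $\{h>jbN\}$. Let $U$ be the set of remaining sites of $U_0$ with $h>(j-1)bN$. Let the spins of $U$ vary, together with the edges inside $U_0$ that touch $U$ but no frozen cluster. This partitions $F\cap J_{j+1}$ into classes for a strip of thickness $2bN$. By \eqref{deep}, applied in the half-plane $\{h>(j-1)bN\}$, the event $J_j$ fails with Gibbs probability at most $CN^2e^{-cN}$. Lemma~\ref{lem:block}(b), with $A'$ the whole space, bounds $\nu(F\cap J_{j+1}\setminus J_j)$. The event $J_j$ always holds when $\Lambda$ does not meet $\{h>jbN\}$ or $\{h\le(j-1)bN\}$, so only boundedly many $j$ contribute. Summing over them gives the claim.
\end{proof}

Let $M_y$ be the event that the open cluster of $y$ has diameter at most $2bN$. Apply Lemma~\ref{lem:sweep} in both coordinate directions, with $F=G_x$ and $U_0$ the set of sites not connected to $(x+2RNW)^c$. Choose $h>2bN$ on $x+2RNW$. We obtain
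\begin{equation}\label{melt}
\nu(G_x\setminus M_y)\le e^{CbN}I_{x+3RNW}(\nu)+e^{-c(b)N}\qquad\text{for }y\in x+RNW .
\end{equation}

\subsection{Filling the hull and growing the droplet}
Take $x=0$ and write $G=G_0$. Fix a small $\delta\le1/6$ with $1/\delta$ an integer. For a convex body $K$ put
\[
D(K)=\{NK\nlra(2RNW)^c\},
\]
so that $G=D(RW)$. The blocks used below have $T_B\le e^{C_1\delta N}$, where $C_1$ depends only on $q$. Put $\mathsf I=e^{C_1\delta N}I_{3RNW}(\nu)$, and write
\[
A\prec_uA'\qquad\text{if}\qquad\nu(A\setminus G)\le e^{uN+o(N)}\big(\mathsf I+\nu(A'\setminus G)\big).
\]
The costs $u\ge0$ add under composition. In this subsection $R$ is so large that all blocks lie in $(R-1)NW$. Their updates then do not affect $G$.

Suppose that closing a fixed set of $O(\delta N)$ edges maps $A$ into $A'$. Letting only these edges vary in Lemma~\ref{lem:block}(b), we get $A\prec_{C\delta}A'$.

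\begin{lemma}[Filling the hull]\label{lem:hull}
Let $K$ be compact and convex with $P(K)\ge2w$. Let $A(K,\epsilon)$ be the event that some connected set $\gamma$ of dual edges has $[\gamma]/N$ within Hausdorff distance $\epsilon$ of $K$. There are $\epsilon>0$ and a convex body $K_0\supset K$ such that $A(K,\epsilon)\prec_{C\delta}D(K_0)$.
\end{lemma}
\begin{proof}
For every $k$, one can find at most $k$ extreme points $x_i$ of $K$ whose hull is within distance $C_K/k^2$ of $K$. To see this, cut $\partial K$ into arcs whose length and total turning are $O(1/k)$, and replace each non-extreme cut point by the ends of the segment containing it. Put $a=2C_K/k^2$, with $k$ so large that $ka\le\delta$. Draw on the dual lattice a square of radius $aN$ around each $Nx_i$. Let $\Pi$ be the convex hull of these squares, and $K_0=K+\Lambda_{a/4}$. Then $NK_0$ is at distance at least $aN/5$ from $\Pi^c$.

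For small $\epsilon$, the set $\gamma$ lies in $\Pi$ and meets the boundary of every square. Close the edges crossing these boundaries, at cost $C\delta$. Now a connected set of dual edges in $\Pi$ contains all the corners of $\Pi$.

Each edge leaving $\Pi$ does so through exactly one side. Let $\cC_i$ be the set of sites of $\Pi$ joined inside $\Pi$ to an open edge leaving through side $i$. The sets $\cC_i$ are pairwise disjoint, because an open path between two sides would separate two corners.

Let $b=\min\{a/20,\delta\}$. Let $F_i$ be the event that all these sets are disjoint and that the first $i$ of them stay within distance $2bN$ of the lines supporting their sides. We have shown that $A(K,\epsilon)\prec_{C\delta}F_0$. Apply Lemma~\ref{lem:sweep} with $F=F_{i-1}\setminus G$, with $U_0=\Pi\setminus\bigcup_{j\ne i}\cC_j$, and with $h$ the distance to the line of side $i$. The allowed changes preserve each $\cC_j$ with $j\ne i$ and keep $\cC_i$ inside $U_0$, so the hypotheses hold. Since $F_{i-1}\cap J\subset F_i$, we get $F_{i-1}\prec_0F_i$. When all sides have been treated, no $\cC_i$ meets $NK_0$, and $D(K_0)$ holds.
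\end{proof}

\begin{lemma}[One step of growth]\label{lem:grow}
For convex bodies $K\subset K'\subset K+\delta W$,
\[
D(K)\prec_uD(K')\qquad\text{with}\qquad u=\cF(K')-\cF_*(K,K+\delta W).
\]
\end{lemma}
\begin{proof}
Let $0<a\le\delta$ and $\Omega=K+(\delta+a)W$. Choose a convex body $K^-$ in the interior of $K$ with $K\subset K^-+aW$. On $D(K)\setminus G$, freeze the clusters of the sites of $NK$. Let the other spins of $N\Omega$ vary, together with the edges that touch them but no frozen cluster. This is a partition into classes for the annulus $N\Omega\setminus NK$.

Write $\phi=\phi^1_{N\Omega}$, $B=\{NK'\nlra\infty\}$ and $B_0=\{NK^-\nlra(NK)^c\}$. By Lemma~\ref{lem:dom}, the Gibbs probability of $D(K')$ in each class is at least
\[
\phi(B\mid\text{all edges touching $NK$ are closed})\ge\phi(B\mid B_0).
\]
The inequality holds because $B$ is decreasing and $B_0$ depends only on edges touching $NK$. Revealing the infinite cluster and using (K1) gives $\phi(B_0\mid B)\ge1/2$. Hence, by Lemma~\ref{lem:weights},
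\[
\phi(B\mid B_0)\ge\frac{Z_{N\Omega}(NK'\nlra\infty)}{2Z_{N\Omega}(NK^-\nlra\infty)}\ge e^{-N(\cF(K')-\cF_*(K^-,\Omega))-o(N)}.
\]
Apply Lemma~\ref{lem:block}(b) with $\alpha=1$. Finally, $\cF_*(K^-,\Omega)\to\cF_*(K,K+\delta W)$ as $a\to0$, by compactness.
\end{proof}

\subsection{Proof of the local inequality}
\begin{proof}[Proof of Proposition~\ref{prop:local}]
\textbf{Step 1: nucleation.} If $rW\subset K'\subset(r+\delta)W$, then $\cF(K')\ge P(K')-P(K')^2/(4w)$. This bound is concave in $P(K')$, so $\cF_*(rW,(r+\delta)W)$ is attained at one of the two Wulff shapes. Lemma~\ref{lem:grow} gives
\begin{equation}\label{wulffstep}
D(rW)\prec_uD((r+\delta)W),\qquad u=\big(\cF((r+\delta)W)-\cF(rW)\big)_+ ,
\end{equation}
and the same holds for translates. Closing the edges that leave $\delta NW$ produces $D(\delta W)$ from any configuration. The positive increments of $r\mapsto\cF(rW)$ sum to at most $w$. Therefore
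\begin{equation}\label{step1}
\{\text{all configurations}\}\prec_{w+C\delta}D(4W).
\end{equation}

\textbf{Step 2: every supercritical set can grow.} By compactness, $A_0$ is covered by finitely many of the events $A(K,\epsilon)$ of Lemma~\ref{lem:hull}. For each resulting $K_0$, let $K_{n+1}$ be a minimizer in $\cF_*(K_n,K_n+\delta W)$. Then $D(K_n)\prec_0D(K_{n+1})$. Since $P(K_n)\ge P(K_0)\ge2w$, \eqref{steiner} gives
\[
\cF(K_{n+1})\le\cF(K_n+\delta W)=\cF(K_n)-\delta\big(P(K_n)-2w\big)-\delta^2w\le\cF(K_n)-\delta^2w .
\]
After finitely many steps $\cF(K_n)<0$, so $K_n\supset z+W$ for some $z$. The steps \eqref{wulffstep} centred at $z$ have no cost for $r\ge1$, and finitely many of them cover $4W$. Therefore
\begin{equation}\label{step2}
A_0\prec_{C\delta}D(4W).
\end{equation}
The sets used in Steps 1 and 2 do not depend on $R$.

\textbf{Step 3: spreading.} Let $r_j=4+j\delta$, $E_j=D(r_jW)$ and $a_j=\nu(E_j\setminus E_{j+1})$. Suppose that $r_{j+2}\le2R$. On $E_j\setminus E_{j+2}$, freeze the clusters of $r_jNW$. Let the rest of $(r_j+3\delta/2)NW$ vary, as in Lemma~\ref{lem:grow}. This affects neither $E_j$ nor $E_{j+2}$. By \eqref{deep}, $E_{j+1}$ fails with Gibbs probability at most $CN^2e^{-c(\delta)N}$. Lemma~\ref{lem:block}(b), with $A=E_{j+1}^c$ and $A'=E_{j+1}$, gives
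\[
a_j\le12\,\mathsf I+e^{-cN}a_{j+1},
\]
where $c>0$ depends on $\delta$ but not on $j$ or $R$. If $r_j<R$, we can iterate at least $R/\delta-2$ times. Summing over these $j$,
\[
\nu(D(4W)\setminus G)\le\frac R\delta\Big(24\,\mathsf I+e^{-cN(R/\delta-2)}\Big).
\]
Insert this bound in \eqref{step1} and \eqref{step2}. Choose first $\delta$ small and then $R$ large.
\end{proof}

\section{Asymptotic behavior: proof of the main results}\label{sec:dyn}
\subsection{Lower bound on the lifetime and the critical droplet}
The \emph{restricted dynamics} suppresses all updates that would leave $\cR$. An allowed update cannot change the colour of the sea, since the sea contains a non-contractible circuit away from the updated site. So $\pi^m$ is stationary for the restricted dynamics. By Corollary~\ref{cor:exit}, updates at a given site are suppressed at rate at most $e^{-wN+o(N)}$.

\begin{proof}[Proof of Theorem~\ref{thm:life}(a)]
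Drive the true and the restricted dynamics by the same randomness, from the same initial state. If $\lambda<w-2\kappa$, then with probability tending to one no update is suppressed before time $t$. If $\lambda<w/3$, put $t'=\max\{t,N\}$. The expected number of suppressed updates in $\Lambda_{2C_*t'}$ before time $t$ is at most $Ct'^3e^{-wN+o(N)}$, which tends to zero. By the finite speed of propagation, in both cases the two processes agree in any fixed box at time $t$, with probability tending to one. Now use Proposition~\ref{prop:phases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gate}]
The bound on the rate of suppressed updates gives $\PP(T_\cR\le t)\le tL^2e^{-wN+o(N)}$. Conversely, on $\cR$ all the events $G_x$ fail. Summing Proposition~\ref{prop:local} over $x$ shows that every law $\nu$ supported on $\cR$ has $I_\T(\nu)\ge L^2e^{-(w+2\eta)N}$. This is a lower bound on the principal Dirichlet eigenvalue of $\cR$, so
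\[
\PP(T_\cR>t)\le\exp\{-tL^2e^{-(w+2\eta)N}\}.
\]
As $\eta$ is arbitrary, the first claim follows. Take $t=L^{-2}e^{(w+3\eta)N}$. By Corollary~\ref{cor:exit}, an exit with the wrong shape occurs before time $t$ with probability at most $e^{(3\eta-c)N}$, which tends to zero for small $\eta$.
\end{proof}

\subsection{Relaxation of the disordered phase and the mixing time}
Fix $b$ in the definition of $M_y$ as a small constant depending only on $q$. In particular, let the factor $e^{CbN}$ in \eqref{melt} be at most $e^{wN/8}$. Write $\nu^\sigma$ for the spin marginal of $\nu$.

\begin{lemma}\label{lem:entropy}
For every $c>0$ there is $c'>0$ with the following property, for large $N$. If $I_x(\nu)\le e^{-wN/4}$ and $\nu(M_x^c)\le e^{-cN}$ for all $x\in\T$, then $\Ent(\nu^\sigma|\mu_\beta)\le L^2e^{-c'N}$.
\end{lemma}
\begin{proof}
Let $n=20bN$ and $n'=e^{\epsilon N}$, where $\epsilon$ is small. A \emph{bar} is a rectangle of height at most $3n$ and length at most $3n'$, which may wrap around the torus horizontally. Let $S^+$ be the $n/3$-neighbourhood of a bar $S$. Below, ``close'' means within total variation distance $\zeta=e^{-c_1N}$, where $c_1>0$ does not depend on $\epsilon$ once $\epsilon$ is small.

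In the notation of Lemma~\ref{lem:block}(a), resampling the stars of $B$ changes the density $f^2$ by at most $4\|f-\bar f\|_2$ in $L^1$. Since $b$ is small, $\nu$ is therefore close to the law obtained by resampling $S$ or $S^+$.

In the law resampled on $S^+$, reveal the clusters of $(S^+)^c$. By the hypothesis on $M_x$, outside an event of probability $\zeta$ they stay at distance $n/6$ from $S$. The remaining set $U$ then carries the free measure. This free measure is dominated by the FK measure of the torus. Couple the two monotonically while revealing the clusters of $U^c$ in the larger one. They have the same clusters on $S$, unless $S$ is joined to $U^c$ in the larger one. By \eqref{deep} and (K1), this has probability at most $\zeta$. We conclude that
\begin{equation}\label{indep}
\text{the $\nu$-law of $(\sigma_S,\sigma_{(S^+)^c})$ is close to }\ \mu_\beta|_S\otimes\nu^\sigma|_{(S^+)^c}.
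\end{equation}

Draw horizontal lines with gaps between $n$ and $2n$. If $L>3n'$, draw also vertical lines with gaps between $n'$ and $2n'$, and let $V$ be their $n$-neighbourhood. Otherwise let $V=\varnothing$. The set $\T\setminus V$ splits into pieces $S$ of the horizontal lines and bars $B$ between them. Let $\mathsf S$ denote Shannon entropy. The chain rule, applied first to the pieces and then to the bars, gives
\begin{align*}
\mathsf S(\nu^\sigma)&\ge\sum_S\mathsf S_\nu(\sigma_S\mid\sigma_{(S^+)^c})+\sum_B\mathsf S_\nu(\sigma_B\mid\sigma_{B^c}),\\
\mathsf S(\mu_\beta)&\le|V|\log q+\sum_S\mathsf S_{\mu_\beta}(\sigma_S)+\sum_B\mathsf S_{\mu_\beta}(\sigma_B\mid\sigma_{B^c}).
\end{align*}
The second line uses the Markov property of $\mu_\beta$. By Fano's inequality, corresponding terms of the two lines differ by at most $CN\zeta$ per site. For $S$ this follows from \eqref{indep}. For $B$, the conditional law under $\nu$ is on average close to the Gibbs law, and the law of the boundary spins is close to that under $\mu_\beta$, again by \eqref{indep}. Similarly, $|\nu(H)-\mu_\beta(H)|\le CL^2\zeta$. Since $|V|\le CL^2n/n'$, the claim follows from
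\[
\Ent(\nu^\sigma|\mu_\beta)=\beta\big(\nu(H)-\mu_\beta(H)\big)+\mathsf S(\mu_\beta)-\mathsf S(\nu^\sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Start from any state. By \eqref{global} there is $t\le e^{(w+3\eta)N}$ with $I_\T(\nu_t)\le e^{-(w+2\eta)N}$. Proposition~\ref{prop:local} gives $\nu_t(G_x^c)\le2e^{-\eta N}$ for all $x$, and \eqref{melt} gives $\nu_t(M_x^c)\le e^{-cN}$. As $L=e^{o(N)}$, Lemma~\ref{lem:entropy} shows that $\Ent(\nu_t^\sigma|\mu_\beta)\to0$. Hence $t_{\rm mix}\le e^{(w+3\eta)N}$, by Pinsker's inequality.

The matching lower bound follows from Theorem~\ref{thm:life}(a) and Proposition~\ref{prop:phases}, because $\mu^m$ and $\mu^{\dis}$ are mutually singular. Finally, $c\le t_{\rm mix}\cdot\mathrm{gap}\le CL^2$.
\end{proof}

\subsection{Free energy released by the first droplets}
From now on, fix $\eta\le w/1000$ and a corresponding $R$ from Proposition~\ref{prop:local}. Choose $R_1$ with $3RW\subset\Lambda_{R_1}$. Define the set of \emph{defects} and the \emph{invaded region} by
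\[
\cD=\{x\in\cA:\ G_x\text{ fails}\},\qquad\cS=\{y:\ \Lambda_{R_1N}(y)\cap\cA\ne\varnothing\}.
\]
A subscript $t$ indicates that the set is computed in $\xi_t$. We claim that
\begin{equation}\label{boundary}
\text{every site of $\cS^c$ adjacent to $\cS$ is within distance $R_1N+1$ of a defect.}
\end{equation}
Indeed, such a site $y$ is within this distance of some $z\in\cA$. If $G_z$ held, a supercritical dual circuit around $z$ would cross the segment from $z$ to $y$ at distance at least $cN$ from $z$. The sites next to this circuit are in $\cA$, so $y$ would be in $\cS$. In particular, the edge boundary of $\cS$ has size at most $CN^2|\cD|$.

Let $V$ be either the torus or a box $\Lambda_\ell$ with $2N^2\le\ell\le L/10$, and suppose that $|V|\le e^{wN}$. Run the dynamics from $\pi^m$, updating only the sites of $V$. Let $V_0=\{x:\ x+3RNW\subset V\}$ and
\[
\Psi=\sum_{x\in V_0}\big(\one_{A_x\setminus G_x}+e^{-wN}\one_{G_x^c}\big),\qquad\Sigma(t)=\int_0^t\Psi(\xi_u)\,du,\qquad r_0=\min\{1,|V_0|e^{-wN}\}.
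\]
Call a configuration \emph{interior} if $V=\T$, or if $V=\Lambda_\ell$ and $\cA\subset\Lambda_{\ell-N^2}$. Call a time $t$ \emph{active} if $\xi_t$ is interior and $|\cS_t|\le L^2/2$.

\begin{lemma}\label{lem:fk}
With probability at least $1-2e^{-wN}$, the following statements hold.
\begin{itemize}
\item[\rm(a)] Outside a set of times of measure at most one, $\Sigma(t)\le e^{3\eta N}(1+|\cA_t|)$ for all $t\le e^{2wN}$ at which $\xi_t$ is interior.
\item[\rm(b)] If $t\le e^{2wN}$ and the active times in $[0,t]$ have measure $u\ge e^{4\eta N}/r_0$, then $\Sigma(t)\ge e^{-4\eta N}u^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Condition on everything outside the stars of $V$, and let $\bP_V$ be the conditional Gibbs law. The initial law is $\bP_V(\cdot\mid\cR^m)$, where $\cR^m$ is the event defining $\pi^m$, and $\bP_V(\cR^m)\ge\bP_V(\cR)/q$. Summing Proposition~\ref{prop:local} over $V_0$ gives
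\[
e^{-2\eta N}\nu(\Psi)\le I_V(\nu)+e^{-9wN}\qquad\text{for all }\nu .
\]
So the generator plus $e^{-2\eta N}\Psi$ has spectrum bounded above by $e^{-9wN}$ in $L^2(\bP_V)$. By the Feynman--Kac formula, for $t\le e^{2wN}$ and any event $B$,
\[
\EE\big[\exp\{e^{-2\eta N}\Sigma(t)\};\ \xi_t\in B\big]\le2\big(q\,\bP_V(B)/\bP_V(\cR)\big)^{1/2}.
\]

Let $B$ be the set of interior configurations with $|\cA|=j$. Opening the four edges at each site of $\cA$ maps the edge configuration into $\cR$. When $V$ is a box, this does not join frozen spins of different colours. Indeed, a frozen site whose colour is not $m$ is surrounded by a dual circuit, which is not supercritical and hence stays far from $\cA$. Counting preimages gives $\bP_V(B)\le(C|V|)^j\,\bP_V(\cR)$. By Markov's inequality and a sum over $j$, the bound in (a) fails at a given time with probability at most $2e^{-3wN}$. Fubini's theorem gives (a).

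At an active time, either $\cA=\varnothing$ and $\Psi=|V_0|e^{-wN}$, or else \eqref{boundary} and the isoperimetric inequality give
\[
\Psi\ge|\cD|\ge\max\{1,\ cN^{-2}|\cA|^{1/2}\}.
\]
In both cases $\Psi\ge r_0$. After the first half of the active times, therefore, $\Sigma\ge e^{4\eta N}/2$. At later active times outside the exceptional set, (a) gives $|\cA|\ge e^{-3\eta N}\Sigma/2$, and so
\[
\frac d{dt}\Sigma^{1/2}\ge cN^{-2}e^{-3\eta N/2}.
\]
Integrating proves (b).
\end{proof}

\subsection{Local balance of free energy}
Let $\bP_n$ be the joint measure on $\Lambda_n$ with free boundary conditions. Write $\nu|_n$ for the marginal of $\nu$ on the spins and edges inside $\Lambda_n$, and put $\Ent_n(\nu)=\Ent(\nu|_n\,|\,\bP_n)$. In the next lemma the dynamics runs on the whole torus, from any initial law.

\begin{lemma}\label{lem:balance}
Let $\ell\le t$ and $\ell\le L/10$. Let $F$ be an event determined by $\xi_t$ with $\PP(F)\ge e^{-\ell}$, and let $Q_u$ be the law of $\xi_u$ given $F$. Suppose that $B\ge0$ and that $\Ent_n(Q_0)-\Ent_n(Q_t)\le B$ for $2\ell\le n\le3\ell$. Then
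\[
\int_0^tI_{\Lambda_{2\ell-1}}(Q_u|_{2\ell})\,du\le C\big(B+t\sqrt\ell\big).
\]
\end{lemma}
\begin{proof}
Let $h_u(\xi)=\PP(F\mid\xi_u=\xi)$. For $0<u<t$, both $h_u$ and $Q_u$ are strictly positive. The conditioned process is Markov, with rates $\mathsf p_x(\xi,\xi')h_u(\xi')/h_u(\xi)$. Put $\Phi(r)=r\log r-r+1$ and
\[
k_x(u)=\sum_{\xi,\xi'}Q_u(\xi)\,\mathsf p_x(\xi,\xi')\,\Phi\big(h_u(\xi')/h_u(\xi)\big).
\]
The backward equation for $h_u$ gives $\frac d{du}Q_u(\log h_u)=\sum_xk_x(u)$. We have $Q_t(\log h_t)=0$, and $Q_0(\log h_0)\ge\log\PP(F)$ by Jensen's inequality. Hence
\begin{equation}\label{cost}
\int_0^t\sum_xk_x(u)\,du\le\ell .
\end{equation}

Fix $n$ and $u$. Only updates at sites $x\in\Lambda_n$ affect the marginal. Let $J_x(\zeta,\zeta')$ be the image of $Q_u(\xi)\mathsf p_x(\xi,\xi')$ under restriction of both configurations to $\Lambda_n$. Define $\hat J_x$ in the same way from the conditioned rates, and put $J_x^*(\zeta,\zeta')=J_x(\zeta',\zeta)$. Then $\sum J_x=1$, and $\sum J_x\Phi(\hat J_x/J_x)\le k_x$ by convexity. Let
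\[
i^n_x=\frac12\sum\big(\sqrt{J_x}-\sqrt{J^*_x}\big)^2 .
\]
This quantity increases with $n$, by the Cauchy--Schwarz inequality, and it equals $I_x(Q_u|_n)$ for $x\in\Lambda_{n-1}$. With $g=dQ_u|_n/d\bP_n$,
\[
\frac d{du}\Ent_n(Q_u)=\sum_{x\in\Lambda_n}\sum_{\zeta,\zeta'}\hat J_x\log\frac{g(\zeta')}{g(\zeta)},\qquad\log\frac{g(\zeta')}{g(\zeta)}=\log\frac{J_x^*}{J_x}+a_x(\zeta,\zeta').
\]
Here $a_x$ is antisymmetric. It is bounded, because the allowed transition probabilities are bounded below. It vanishes for $x\in\Lambda_{n-1}$, by reversibility.

Young's inequality $ry\le\Phi(r)+e^y-1$, with $r=\hat J_x/J_x$ and $y=\frac12\log(J_x^*/J_x)$, gives
\[
\sum\hat J_x\log(J^*_x/J_x)\le2k_x-2i_x^n .
\]
For a boundary site, antisymmetry and the bound $|r-1|\le C(\Phi(r)+\sqrt{\Phi(r)})$ give
\[
\sum\hat J_xa_x=\sum(\hat J_x-J_x)a_x+\frac12\sum(J_x-J_x^*)a_x\le C\big(k_x+\sqrt{k_x}+\sqrt{i_x^n}\big).
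\]
Let $\Theta_n=\int_0^t\sum_{x\in\Lambda_n}i_x^n\,du$, and let $\vartheta_n$ be the part of $\Theta_n$ coming from $\Lambda_n\setminus\Lambda_{n-1}$. Then $\Theta_n\ge\Theta_{n-1}+\vartheta_n$. Integrating in time and using \eqref{cost} and $\ell\le t$, we find for $2\ell\le n\le3\ell$ that
\begin{equation}\label{hs}
2\Theta_n\le B+Ct\sqrt\ell+C\sqrt{\ell t\,\vartheta_n}.
\end{equation}
Since $\vartheta_n\le\Theta_n$, this first gives $\Theta_{3\ell}\le C(B+\ell t)$. Some $n\in(2\ell,3\ell]$ has $\vartheta_n\le\Theta_{3\ell}/\ell$. For this $n$, \eqref{hs} gives $\Theta_{2\ell}\le\Theta_n\le C(B+t\sqrt\ell)$.
\end{proof}

\subsection{Upper bound on the lifetime}
\begin{proof}[Proof of Theorem~\ref{thm:life}(b)]
The laws $\nu_t$ are translation invariant. In the first two parts of the proof we find a time $t_*\le e^{(\lambda_c+107\eta)N}$ such that
\begin{equation}\label{goal}
I_0(\nu_{t_*})\le e^{-wN/4},\qquad\nu_{t_*}(0\notin\cS)\le Ce^{-\eta N}.
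\end{equation}

\textbf{Case 1: $\kappa\le w/3$.} Let $T=e^{6\eta N}(L+e^{wN}L^{-2})$, so that $e^{wN/3}\le T\le e^{(\lambda_c+7\eta)N}$. Apply Lemma~\ref{lem:fk} with $V=\T$. Part (a), at a non-exceptional time in $[T,2T]$, gives $\Sigma(T)\le2e^{3\eta N}L^2$. By part (b), the active times in $[0,T]$ have measure at most $e^{-2\eta N}T$. At all other times $\cS$ covers more than half of the torus. Then \eqref{boundary} and the isoperimetric inequality give $|\cS^c|\le CLN^2\Psi$. Thus, with probability at least $1-2e^{-wN}$,
\[
\int_0^T|\cS_t^c|\,dt\le e^{-2\eta N}TL^2+CLN^2\Sigma(T)\le e^{-\eta N}TL^2 .
\]
So the average of $\nu_t(0\notin\cS)$ over $[0,T]$ is at most $2e^{-\eta N}$. By \eqref{global}, the average of $I_0(\nu_t)$ is at most $C/T$. Hence some $t_*\le T$ satisfies \eqref{goal}.

\textbf{Case 2: $\kappa>w/3$.} Take $\eta<(\kappa-w/3)/7$, and put
\[
t_1=e^{(w/3-6\eta)N},\qquad\ell=e^{(w/3+6\eta)N},\qquad T=e^{100\eta N}\ell,\qquad j=e^{-50\eta N}\ell^2 .
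\]

\emph{Step 1: early dissipation.} We claim that, with probability at least $1-e^{-5\eta N}$,
\begin{equation}\label{early}
\int_0^{t_1}|\cD_u\cap\Lambda_\ell|\,du\ge e^{-29\eta N}\ell^2 .
\end{equation}
Let $\xi^V$ be the process in which only $V=\Lambda_\ell$ is updated, and let $\tilde\xi^V$ be its restricted version, for which $\pi^m$ is stationary. Drive $\xi$, $\xi^V$ and $\tilde\xi^V$ by the same randomness. The expected number of updates suppressed outside $\Lambda_{\ell-4C_*t_1}$ before time $t_1$ is at most
\[
Ct_1^2\ell\,e^{-wN+o(N)}=e^{-6\eta N+o(N)} .
\]
Suppose that there is none. By the finite speed of propagation, up to a negligible event and until time $t_1$, the process $\xi^V$ agrees with $\tilde\xi^V$ outside $\Lambda_{\ell-3C_*t_1}$, and with $\xi$ inside $\Lambda_{\ell-C_*t_1}$. Then the set $\cA$ of $\xi^V$ stays in $\Lambda_{\ell-2C_*t_1}$. So all times up to $t_1$ are active for $\xi^V$, and its defects are also defects of $\xi$.

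Since $t_1r_0$ is of order $e^{6\eta N}$, Lemma~\ref{lem:fk}(b) gives $\Sigma(t_1)\ge e^{-4\eta N}t_1^2=e^{-28\eta N}\ell^2$. The terms $e^{-wN}\one_{G_x^c}$ contribute at most $Ce^{6\eta N}$ to $\Sigma(t_1)$. This proves \eqref{early}.

\emph{Step 2: a dichotomy at a later time.} By \eqref{global}, choose $t_*\in[T,2T]$ with $I_0(\nu_{t_*})\le C/T$. Proposition~\ref{prop:local} gives $\EE|\cD_{t_*}\cap\Lambda_{4\ell}|\le e^{-98\eta N}\ell$. We use \eqref{boundary} and the isoperimetric inequality in the box $\Lambda_{3\ell}$. With probability at least $1-e^{-40\eta N}$, one of the sets $\Lambda_{3\ell}\cap\cS_{t_*}$ and $\Lambda_{3\ell}\setminus\cS_{t_*}$ has at most $j$ sites. Let
\[
F=\{|\cA_{t_*}\cap\Lambda_{3\ell}|\le j\}.
\]
Since $\cA\subset\cS$, translation invariance gives $\nu_{t_*}(0\notin\cS)\le\PP(F)+2e^{-40\eta N}$. So \eqref{goal} holds if $\PP(F)\le e^{-\eta N}$.

\emph{Step 3: the metastable phase cannot return.} Suppose that $\PP(F)>e^{-\eta N}$, and let $Q_u$ be the law of $\xi_u$ given $F$. For $2\ell\le n\le3\ell$, let $\cR_n$ be the event that the edges inside $\Lambda_n$ produce no supercritical set.

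The weights inside and outside $\Lambda_n$ factorize up to $e^{Cn}$. Two edge configurations without supercritical sets, one inside and one outside, combine into an element of $\cR$ once the boundary circuit of $\Lambda_n$ is opened. Therefore $\pi^m|_n\le e^{Cn}\bP_n(\cdot\mid\cR_n)$. As $Q_0\le\pi^m/\PP(F)$,
\[
\Ent_n(Q_0)\le-\log\bP_n(\cR_n)+C\ell .
\]
On $F$, opening the edges at no more than $j$ sites produces $\cR_n$. So $Q_{t_*}|_n$ is supported on a set of $\bP_n$-measure at most $e^{CNj}\bP_n(\cR_n)$, and
\[
\Ent_n(Q_{t_*})\ge-\log\bP_n(\cR_n)-CNj .
\]
Thus Lemma~\ref{lem:balance} applies with $B=CNj$. Also $t_*\sqrt\ell\le2j$, because $\eta\le w/1000$. Apply Proposition~\ref{prop:local} to the laws $Q_u|_{2\ell}$ and sum over $x\in\Lambda_\ell$. This gives
\[
\int_0^{t_*}Q_u\big(|\cD\cap\Lambda_\ell|\big)\,du\le CN^3e^{\eta N}j\le e^{-48\eta N}\ell^2 .
\]
But \eqref{early} has conditional probability at least $1/2$ given $F$, so the left side is at least $\frac12e^{-29\eta N}\ell^2$. This contradiction proves \eqref{goal}.

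\textbf{Conclusion.} Choose $R'\geq R$ with $\Lambda_{R_1}\subset R'W$, and let $G'_z$ be the event $G_z$ for this radius. Writing $\nu=\nu_{t_*}$, we have
\[
\nu(M_0^c)\le\nu(0\notin\cS)+\sum_{z\in\Lambda_{R_1N}}\big(\nu(A_z\setminus G'_z)+\nu(G'_z\setminus M_0)\big)\le e^{-cN},
\]
by \eqref{goal}, Proposition~\ref{prop:local} and \eqref{melt}. Relative entropy decreases in time, so Lemma~\ref{lem:entropy} gives
\[
\Ent(\nu_t^\sigma|\mu_\beta)\le L^2e^{-c'N}\qquad\text{for all }t\ge t_* .
\]

Place $cL^2/N^2$ disjoint, non-adjacent lattice translates of $4NW$ in the torus. Under $\mu_\beta$ they are independent given the spins outside their union, and relative entropy with respect to a product measure is superadditive. Hence, for one of them, the average relative entropy of the conditional law tends to zero. Pinsker's inequality, \eqref{uniform} and translation invariance show that $\nu_t^\sigma$ converges locally to $\mu^{\dis}$, uniformly in $t\ge t_*$. Since $\eta$ is arbitrarily small, (b) follows.

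Finally, consider the dynamics on $\Z^2$. For fixed $\beta$ and $t$, the finite speed of propagation shows that its local law at time $t$ is the limit of the local laws on the tori along which $\pi^m$ converges. Choosing $L(\beta)$ large enough along this sequence reduces the last statement of the theorem to the case $\kappa=\infty$.
\end{proof}

\end{document}
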